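\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{thm}[propo]{Theorem}
\newtheorem{coro}[propo]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\PL}{\mathbb P^1(L)}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Gab}{\operatorname{Gab}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Decoding for Network Coding:\\ Gabidulin Codes Are NP-Hard Just Beyond Half the Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the correction of rank errors with Gabidulin codes, the
rank-metric analogue of Reed--Solomon codes and the basis of the
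K\"otter--Kschischang scheme for network coding. These codes are
efficiently decodable below half their minimum distance $d$. We prove that,
to first order, this radius cannot be improved. For every base field, every
rate, every aspect ratio and every $\ve\in(0,1)$, correcting
$d/2+\lfloor m^{\ve}\rfloor$ rank errors in an $n\times m$ Gabidulin code is
NP-hard under randomized reductions. This includes the standard square
code, and it remains true if exactly one codeword lies within the decoding
radius. The proof constructs received words with exponentially many
nearby codewords, and determines all of them by an expansion in skew
Laurent series.
\end{abstract}

\section{Introduction}

In a network that performs random linear network coding, one corrupted
packet may contaminate every packet that reaches the receiver. The damage is
nevertheless small in the right metric: the matrix of received packets
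differs from the correct one by a matrix of low rank. K\"otter and
Kschischang \cite{KK08} designed codes for such errors, and their codes are
Gabidulin codes with a header attached \cite{SKK08}. They have optimal
minimum distance and can be decoded efficiently below half of it.

Montanari and Urbanke \cite{MU07} computed the capacity of the channel with
random rank errors. It is strictly larger than the rate that any decoder
confined to half the distance can support. This raises the question of
whether the same codes admit a better decoder. For Reed--Solomon codes they
do: the Guruswami--Sudan algorithm \cite{GS99} passes half the distance by a
constant fraction of the length, at every rate and for worst-case errors.
No such algorithm has been found for Gabidulin codes, and to our knowledge no
hardness theorem has been proved for them either.

We answer the question for worst-case errors. Unless
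$\mathrm{NP}=\mathrm{RP}$, no efficient algorithm corrects even
$\lfloor m^{\ve}\rfloor$ errors more than half the distance. The
obstruction is computational and is not caused by a large list of solutions,
since it persists when the solution is unique.

\section{Rank Errors: Background and Related Work}

Suppose that $n$ packets are sent, each consisting of a header of $n$ symbols
and a payload of $m\ge n$ symbols of $\F_q$. The payloads form an $n\times m$
matrix $X$. After normalizing the headers, the receiver holds a matrix $Y$,
and the weight of the error is $\rank(Y-X)$. As in \cite{MU07}, we write
$\lambda=n/(n+m)\le 1/2$ for the header fraction and $\omega$ for the error
weight divided by $n$.

Let $K=\F_{q^m}$ and $\sigma(x)=x^q$. The ring $K[\sigma]$ consists of the
polynomials $\sum a_i\sigma^i$, multiplied according to the rule
$\sigma a=a^q\sigma$. Each polynomial acts on $K$ as an $\F_q$-linear map, and
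products act as compositions. Dimensions and ranks are over $\F_q$ unless
another field is indicated. We use three classical facts \cite{Ore33}.
\begin{enumerate}
\item[(P1)] Degrees add under multiplication. The kernel of a nonzero polynomial
has dimension at most its degree.
\item[(P2)] Every subspace $U\subseteq K$ is the kernel of a unique monic
polynomial $P_U$ of degree $\dim U$. The polynomials vanishing on $U$ are
those of the form $AP_U$.
\item[(P3)] If $U$ is a vector space over a subfield $\F_{q^s}$, then $P_U$ is a
polynomial in $\sigma^s$. In particular it commutes with $\F_{q^s}$.
\end{enumerate}
Given a subspace $H\subseteq K$ of dimension $n$, we identify $n\times m$
matrices with linear maps $H\to K$. The \emph{Gabidulin code}
\cite{Del78,Gab85} is
\[
\Gab(H,k)=\{f|_H:\ f\in K[\sigma],\ \deg f<k\}.
\]
Its rate is $R=k/n$ and its minimum distance is $d=n-k+1$. When $n=m$ we have
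$H=K$, so there is only one such code. Errors of weight less than $d/2$ are
corrected in polynomial time \cite{Gab85}. Counting the headers, this gives the
transmission rate $(1-\lambda)(1-2\omega)$. The capacity for random
errors is $1-\lambda-\omega+\lambda\omega^2$ \cite{MU07}, and it can be
reached efficiently with other codes \cite{MU07,SKK10}.

The known limitations of Gabidulin codes concern list sizes. Wachter-Zeh
\cite{WZ13}, adapting the subspace polynomial method of \cite{BKR10}, found
exponentially large lists at the Johnson radius. Raviv and Wachter-Zeh
\cite{RW16} used subspaces that are linear over a subfield to find such lists, for
suitable parameters, immediately beyond the unique decoding radius.
These results show that a decoder cannot always print all nearby
codewords. They do not exclude finding one of them, finding the nearest, or
decoding whenever the list is short. The algorithms available for these tasks
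take exponential time \cite{Ren20}, and the presumed difficulty of the problem has been used in
cryptographic proposals \cite{LLP19}.

Rank-metric decoding is known to be NP-hard when an \emph{arbitrary} linear
code is part of the input \cite{BFS99,GZ16}. For Reed--Solomon codes,
NP-hardness is known at radii very close to the covering radius, with
evaluation points chosen by the reduction \cite{GV05,GGG18}, while
recent algorithms reach list-decoding capacity over suitable fields
\cite{BCPZZ26,Jer26}. In the rank metric, there are efficient list
decoders for special codes with $m$ well above $n$
\cite{GWX16,XY18}. Random Gabidulin codes over large extension fields
are known to have small lists \cite{GXYZ24,YZ26}.

Our construction takes the use of subfield-linear subspaces from \cite{RW16}.
It also uses the familiar description of all solutions of the key equation by
two generators \cite{WSB10}, which we rederive in the form needed. The main
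new ingredient is Lemma~\ref{lem:rigid}, which gives an \emph{exact}
description of a large list.

\section{Main Results}

Fix a prime power $q$ and rational numbers $\lambda\in(0,1/2]$ and
$R,\ve\in(0,1)$. The notation $o(1)$ refers to the limit of large circuit size.

\begin{thm}[Hardness Beyond Half the Distance]\label{thm:main}
There is a randomized polynomial-time algorithm with the following behavior.
Given a Boolean circuit, it outputs a received word $Y$ and a code $\Gab(H,k)$
over $\F_{q^m}$, with
$n=\lfloor \lambda m/(1-\lambda)\rfloor$, $k/n=R+o(1)$ and $d$ even.
With probability $1-o(1)$, the number of codewords $f$ such that
\begin{equation}\label{eq:radius}
\rank(Y-f)\le d/2+\lfloor m^{\ve}\rfloor
\end{equation}
equals the number of satisfying assignments of the circuit. If the circuit is
satisfiable, such a codeword always exists. The parameters $m,n,k$ depend only on
the size of the circuit.
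\end{thm}

\begin{coro}[Unique Solutions and Preprocessing]\label{coro:main}
Unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm
finds a codeword satisfying \eqref{eq:radius} for these codes, even under the
promise that there is exactly one. For the square codes $(\lambda=1/2)$, no
family of polynomial-size circuits does so, unless
$\mathrm{NP}\subseteq\mathrm{P/poly}$.
\end{coro}

Discussion: The radius \eqref{eq:radius} corresponds to
$\omega=(1-R)/2+o(1)$. Hence finding the nearest codeword, given that its
distance is at most $\omega n$, is easy for every fixed $\omega<(1-R)/2$ and hard
for every fixed $\omega>(1-R)/2$. For Gabidulin codes, the curve
$(1-\lambda)(1-2\omega)$ is thus the threshold of efficient worst-case decoding.

In the square case the reduction has no freedom in choosing the code, and
the whole instance is encoded in $Y$. For $n<m$ the reduction also chooses $H$.
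The theorem concerns worst-case errors and composite values of $m$. It does not
settle the complexity of correcting uniformly random errors, or of correcting a
bounded number of errors beyond $d/2$.

\subsection{Construction of the Received Word}\label{sec:construction}

Write the circuit with NAND gates, and let $N-1$ be the number of its wires
(inputs and gate outputs). By adding dummy gates we may assume that $N$ is
large. Let $p$ be the least prime above $N$, and set
\[
s=N^3,\qquad m=s\,p^{\lceil 4/\ve+6/(1-\ve)\rceil},\qquad T=m/p.
\]
This gives a tower of fields
\[
\F_q\subset L=\F_{q^s}\subset L'=\F_{q^T}\subset K,\qquad [K:L']=p.
\]
Let $\rho=\lambda(1-R)/(2(1-\lambda))<1/2$. The other parameters are
\begin{gather*}
\Delta=\lfloor m^\ve\rfloor,\qquad w=N^2+1,\qquad u=\Delta+w,\qquad e=\Delta+u,\\
h=\lfloor\rho p\rfloor,\qquad \ell=\lceil(4e+6)/\rho\rceil,\qquad
t=hT+\ell s,\qquad k=n-2t+1.
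\end{gather*}
Thus $d=2t$, and the decoding radius is $t+\Delta$. We have $m^\ve\ge N^4$
and $m^{1-\ve}\ge N^6$, so $p^2(\ell s+e)=O(N^5m^\ve)=o(m)$. For large
$N$, therefore,
\begin{equation}\label{eq:params}
u\ge 2N^3,\qquad \ell\ge 3u,\qquad p(\ell s+e)<T,\qquad
h-3\ge\rho p/2,\qquad 2h<p.
\end{equation}
Also $t/m\to\rho$, whence $k/n\to R$. In the first three steps we work with
maps defined on all of $K$.

\medskip\noindent\emph{Step 1: a random subspace.}
Take $\vartheta\in K\setminus L'$. It has degree $p$ over $L'$. Let
\[
W_0=\operatorname{span}_{L'}(1,\vartheta,\dots,\vartheta^{h-1}),\qquad
\zeta=\vartheta^h,
\]
so that $W_0\cap\zeta W_0=0$. Draw $\xi_1,\dots,\xi_\ell$ independently and
uniformly from $K$, and let
\[
W=W_0+L\xi_1+\dots+L\xi_\ell.
\]
Call $W$ \emph{admissible} if $\dim W=t$ and $W\cap\zeta W=0$. If $W$ is not
admissible, output $Y=0$ and any $H$ of dimension $n$.

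\medskip\noindent\emph{Step 2: many codewords at distance $d/2$.}
Let $I=W\oplus\zeta W$. By (P2), $\sigma^m-1=XP_I$ for a monic polynomial $X$ of
degree $m-2t$. Since $\sigma^m-1$ is central, also $P_IX=\sigma^m-1$, so
$\im X\subseteq I$. By (P1) we must have $\im X=I$ and $X=P_{\ker X}$.
Decompose this map as
\[
X=X_1+\zeta X_2,\qquad (X_1,X_2):K\to W\times W\ \text{ onto},
\]
and put $Y_0=X_2$. For a point $z=(z_1:z_2)$ of the projective line $\PL$,
the \emph{candidate} $f_z$ is the codeword
\begin{equation}\label{eq:candidate}
f_z=\frac{z_2}{z_1+\zeta z_2}\,X,\qquad\text{for which}\qquad
Y_0-f_z=\frac{z_1X_2-z_2X_1}{z_1+\zeta z_2}.
\end{equation}
The $q^s+1$ candidates are distinct. Each is at distance exactly $t$
from $Y_0$.

\medskip\noindent\emph{Step 3: writing the circuit into the word.}
For an $\F_q$-subspace $S\subseteq L^r\times L^r$, define the \emph{weight} of
$z\in\PL$ by
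\[
\wt(z)=\dim\{(a,b)\in S:\ z_2a=z_1b\}.
\]
Lemma~\ref{lem:circuit} below provides $r\le3u$ and a space $S$ of dimension $u$
whose points of weight at least $w$ correspond to the satisfying assignments.
Let $(a_j,b_j)$, $1\le j\le u$, be a basis of $S$. Let $\pi:W\to L^r$ be an
$L$-linear surjection, which exists since $r\le\ell$. Define
$\Phi:K\to\F_q^u$ by
\[
\Phi(v)_j=\Tr_{L/\F_q}\bigl(a_j\cdot\pi(X_2v)-b_j\cdot\pi(X_1v)\bigr).
\]
Draw a uniformly random linear map $\iota:\F_q^u\to K$, and let
\[
Y_1=Y_0+\iota\Phi.
\]

\medskip\noindent\emph{Step 4: the aspect ratio.}
If $n=m$, output $Y=Y_1$ and $H=K$. In general, choose $H_1\subseteq\ker X$ of
dimension $m-n$. This is possible because $n\ge 2t$. Let
$H=P_{H_1}(K)$, which has dimension $n$. Since $Y_1$ vanishes on $H_1$, there is
a unique linear map $Y:H\to K$ with $Y_1=YP_{H_1}$. Output $Y$ and $\Gab(H,k)$.

\medskip
As $q$ is fixed and $m$ is polynomial in $N$, all of this takes polynomial time,
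by linear algebra and standard finite field algorithms.

Discussion: The perturbation $\iota\Phi$ brings the candidates that encode
satisfying assignments slightly closer than the other candidates. The
difficulty is to show that no codeword outside the family \eqref{eq:candidate}
comes close. The two parts of $W$ serve this purpose. The large part $W_0$,
which is linear over $L'$, turns the existence of another nearby codeword into an
identity of formal series. The small random part makes every such identity fail.

\section{Proofs}

Section~\ref{sec:aux} lists four lemmas and deduces the theorem and the
corollary from them. Three of the lemmas are elementary and are proved in
Section~\ref{sec:lemmas}. The fourth is the subject of Section~\ref{sec:rigid}.

\subsection{Auxiliary Results and Proof of the Main Theorem}\label{sec:aux}

The first two lemmas describe the candidates.

\begin{lemma}[Assignments versus Heavy Points]\label{lem:circuit}
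One can construct in polynomial time an integer $r\le 3u$ and a subspace
$S\subseteq L^r\times L^r$ of dimension $u$, such that the number of
$z\in\PL$ with $\wt(z)\ge w$ equals the number of satisfying assignments.
\end{lemma}

\begin{lemma}[Weights versus Distances]\label{lem:distance}
Let $W$ be admissible. Then $\rank(Y_1-f_z)\le t+u-\wt(z)$ for every $z\in\PL$.
With probability $1-o(1)$ over $\iota$, equality holds for all $z$.
\end{lemma}

The other two lemmas exclude all remaining codewords.

\begin{lemma}[Key Equation]\label{lem:key}
Let $W$ be admissible, and let $f\in K[\sigma]$ satisfy $\deg f\le m-2t$ and
$\rank(Y_0-f)\le t+e$. Put $\Lambda=P_{\im(Y_0-f)}$. Then
$\dim\ker\Lambda\ge t$, and there are $A,B\in K[\sigma]$ of degree at most $e$
such that, in $K[\sigma]$,
\[
\Lambda=AP_W+BP_W\zeta,\qquad \Lambda f=BP_WX.
\]
\end{lemma}

Call a pair $(A,B)$ \emph{trivial} if it equals $(Qz_1,Qz_2)$ for some
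$Q\in K[\sigma]$ and some nonzero $(z_1,z_2)\in L^2$.

\begin{lemma}[Rigidity]\label{lem:rigid}
With probability $1-o(1)$, the space $W$ is admissible, and every pair $(A,B)$
of polynomials of degree at most $e$ with
$\dim\ker(AP_W+BP_W\zeta)\ge t$ is trivial.
\end{lemma}

\begin{proof}[Proof of the Main Theorem \ref{thm:main}]
For $g$ of degree less than $k$ we have
$\rank(Y-g|_H)=\rank(Y_1-gP_{H_1})$. The map $g\mapsto gP_{H_1}$ is injective,
and its values have degree at most $m-2t$. By (P2) every candidate is among
these values. It therefore suffices to count the polynomials $f$ of degree at most $m-2t$ with
$\rank(Y_1-f)\le t+\Delta$, and to show that they are all candidates.

Assume the high-probability conclusions of Lemmas~\ref{lem:distance} and
\ref{lem:rigid}, and let $f$ be such a polynomial. Then
$\rank(Y_0-f)\le t+\Delta+u=t+e$. The pair given by Lemma~\ref{lem:key} is
trivial, say $(A,B)=(Qz_1,Qz_2)$. By (P3), $P_W$ commutes with $L$. Hence
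\[
\Lambda=QP_W\,(z_1+\zeta z_2),\qquad
\Lambda f=QP_W\,z_2X=\Lambda f_z.
\]
Since $\Lambda\ne0$, we get $f=f_z$. By Lemma~\ref{lem:distance}, a candidate
$f_z$ is within distance $t+\Delta$ of $Y_1$ exactly when
$\wt(z)\ge u-\Delta=w$. Lemma~\ref{lem:circuit} now gives the count.

If the circuit is satisfiable, the inequality in Lemma~\ref{lem:distance}
provides a solution for every admissible $W$ and every $\iota$. If $W$ is not
admissible, the zero codeword is a solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:main}]
Run the reduction, run the decoder for its allotted time, and check whether its
output is a codeword satisfying \eqref{eq:radius}. With bounded error, this
distinguishes circuits having exactly one satisfying assignment from
unsatisfiable ones. By the theorem of Valiant and Vazirani \cite{VV86}, such a
distinguisher implies $\mathrm{NP}=\mathrm{RP}$. For $\lambda=1/2$ the code
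depends only on $N$. Decoding circuits for it can then be given as advice,
and the same argument yields
$\mathrm{NP}\subseteq\mathrm{BPP/poly}=\mathrm{P/poly}$.
\end{proof}

\subsection{Proofs of Lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:circuit}]
Introduce variables $x_1,\dots,x_{N-1}$ for the wires, and one more variable
$x_0$. Consider the following equations over $\F_q$:
\[
x_i^2=x_0x_i,\qquad x_ix_j=x_0^2-x_0x_c,\qquad x_0x_{\rm out}=x_0^2.
\]
The first is imposed for every wire $i$, the second for every gate with inputs
$i,j$ and output $c$, and the third for the output wire. A nonzero solution has
$x_0\ne0$ and $x_i/x_0\in\{0,1\}$. Thus the nonzero solutions, up to scaling,
correspond bijectively to the satisfying assignments.

Let $\mathcal Z$ be the space of symmetric $N\times N$ matrices satisfying the
linear equations obtained by replacing each $x_ix_j$ with $Z_{ij}$. For $x\ne0$,
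a symmetric matrix whose columns are multiples of $x$ is a multiple of $xx^{\top}$.
So $\mathcal Z$ contains a nonzero matrix of this kind if and only if $x$ is a
solution.

Let $\theta$ generate $L$ over $\F_q$. For $y\in\F_q^N$ put
$\varphi(y)=\sum_iy_i\theta^i$ and $\psi(y)=\sum_iy_i\theta^{Ni}$. For vectors
$x,y^0,\dots,y^{N-1}$ we have
\begin{equation}\label{eq:kronecker}
\sum_c\theta^{N^2c}\bigl(\varphi(y^c)\psi(x)-\psi(y^c)\varphi(x)\bigr)
=\sum_{i,j,c}(y^c_ix_j-x_iy^c_j)\,\theta^{i+Nj+N^2c}.
\end{equation}
The powers of $\theta$ on the right are linearly independent, since $s=N^3$.
For $x\ne0$, the expression therefore vanishes exactly when every $y^c$ is a multiple
of $x$. Writing $Z^c$ for the columns of $Z$, define
\begin{align*}
S_0&=\{(\varphi(y),\psi(y)):\ y\in\F_q^N\}\subseteq L\times L,\\
S_1&=\Bigl\{\sum\nolimits_c\theta^{N^2c}(\varphi(Z^c),\psi(Z^c)):\ Z\in\mathcal Z\Bigr\}\subseteq L\times L,\\
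S_2&=\F_q\cdot\bigl((1,0),(0,1)\bigr)\subseteq L^2\times L^2.
\end{align*}
Let $S$ be the direct sum, on disjoint coordinates, of $N^2$ copies of $S_0$,
one copy of $S_1$, and as many copies of $S_2$ as are needed to reach dimension $u$.
This is possible because $N^3+N^2\le u$, and it uses $r\le N^2+1+2u\le3u$
coordinates. Weights add over the summands, and $S_2$ contributes zero at
every point.

For $x\neq0$ let $z(x)=(\varphi(x):\psi(x))$. A point that is not of this form has
weight zero in $S_0$, so its total weight is at most $\dim S_1\le N^2<w$. By
\eqref{eq:kronecker}, $z(x)$ determines $x$ up to scaling and has weight one in
$S_0$. Again by \eqref{eq:kronecker}, its weight in $S_1$ is positive exactly when
$\mathcal Z$ contains a nonzero matrix whose columns are multiples of $x$.
Hence $\wt(z(x))\ge N^2+1$ if and only if $x$ is a solution.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:distance}]
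Put $E=Y_0-f_z$. By \eqref{eq:candidate}, $\ker E$ consists of those $v$ for which
$(X_1v,X_2v)=(z_1y,z_2y)$ with $y\in W$, and every $y\in W$ occurs. For such $v$,
\[
\Phi(v)_j=\Tr_{L/\F_q}\bigl((z_2a_j-z_1b_j)\cdot\pi(y)\bigr).
\]
The trace form is nondegenerate and $\pi$ is onto. So the linear relations among
the coordinates of $\Phi$ on $\ker E$ correspond to the elements $(a,b)\in S$ with
$z_2a=z_1b$. It follows that $\Phi$ has rank $u-\wt(z)$ on $\ker E$, and the map
$v\mapsto(Ev,\Phi v)$ has rank $t+u-\wt(z)$.

The map $Y_1-f_z=E+\iota\Phi$ factors through this one, which proves the
inequality. The ranks agree unless $\iota$ sends a nonzero vector into
$\im E$. The probability that this happens for some $z$ is at most
$(q^s+1)q^{u+t-m}=o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
We have $\rank Y_0=t$, and by (P1) either $f=0$ or $\rank f\ge2t$. Hence
$\dim\ker\Lambda=\rank(Y_0-f)\ge t$.

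As maps, $\Lambda f=\Lambda Y_0$, and $Y_0$ vanishes on $\ker X$. By (P2),
$\Lambda f=B'X$ in $K[\sigma]$, where $\deg B'\le\deg\Lambda\le t+e$. Since
$(X_1,X_2)$ is onto, the equality of maps $B'X=\Lambda Y_0$ says that
\[
B'(y_1+\zeta y_2)=\Lambda(y_2)\qquad\text{for all }y_1,y_2\in W.
\]
Taking $y_2=0$ gives $B'=BP_W$ with $\deg B\le e$. Taking $y_1=0$ then shows that
$\Lambda-BP_W\zeta$ vanishes on $W$. It therefore equals $AP_W$ with
$\deg A\le e$.
\end{proof}

\subsection{Rigidity}\label{sec:rigid}

Put $F=P_{W_0}$ and $G=P_{W_0}\zeta$. Both are $L'$-linear, have degree $hT$,
and have kernels of $L'$-dimension $h$. Moreover $\ker F\cap\ker G=0$. These
properties are symmetric in $F$ and $G$, and they are all that the next two
propositions use.

Let $\D$ be the skew field of formal series $\sum_{i\le i_0}x_i\sigma^i$ with
$x_i\in K$, multiplied by the rule $\sigma^ix=\sigma^i(x)\sigma^i$. Here $\sigma$ is
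an indeterminate, and no relation $\sigma^m=1$ is imposed. Thus
$K[\sigma]\subset\D$. The degree and the leading coefficient of a series refer
to its highest power of $\sigma$. We write $O(\sigma^i)$ for a series of degree at
most $i$.

Let $\D'\subset\D$ consist of the series with coefficients in $L'$. A basis
$v_1,\dots,v_p$ of $K$ over $L'$ is also a basis of $\D$ as a right vector space
over $\D'$. Left multiplication by an element of $\D$ is a $\D'$-linear operator.
So are the operators $\tilde F$ and $\tilde G$ that apply the maps $F$ and $G$ to
each coefficient of a series.

The first proposition transfers a large kernel from $K$ to $\D$.

\begin{propo}[Finite Kernels versus Formal Kernels]\label{prop:formal}
Let $A',B'\in K[\sigma]$ have degree at most $\delta$, where $p\delta<T$. If the
map $A'F+B'G:K\to K$ has a kernel of dimension at least $hT$, then the operator
$A'\tilde F+B'\tilde G$ on $\D$ has a kernel of $\D'$-dimension at least $h$.
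\end{propo}

\begin{proof}
Write $(A'\tilde F+B'\tilde G)v_j=\sum_iv_iM_{ij}$. The entries $M_{ij}$ lie in
$L'[\sigma]$ and have degree at most $\delta$. Since $F$ and $G$ are $L'$-linear,
the same matrix describes the map on $K$:
\[
(A'F+B'G)\Bigl(\sum\nolimits_jv_jx_j\Bigr)=\sum\nolimits_{i,j}v_i\,M_{ij}(x_j),
\qquad x_j\in L'.
\]
Suppose that the conclusion fails. Then $M$ has a square submatrix $M_0$ of size
$c=p-h+1$ that is invertible over $\D'$. We claim that the solutions of
$M_0(x)=0$ in $(L')^c$ form a space of dimension at most $c\delta$. Projecting
onto the other $h-1$ coordinates then shows that the kernel of $A'F+B'G$ has
dimension at most $(h-1)T+c\delta<hT$, a contradiction.

To prove the claim, consider the left module of row vectors
$\mathcal N=L'[\sigma]^c/L'[\sigma]^cM_0$. The map $y\mapsto yM_0$ is injective.
So for every $D>\delta$, the vectors of degree less than $D$ span a subspace
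of $\mathcal N$ of $L'$-dimension at most $cD-c(D-\delta)$. Hence
$\dim_{L'}\mathcal N\le c\delta$.

Each solution $x$ defines an $L'$-linear functional
$\chi_x(y)=\sum_jy_j(x_j)$ on $\mathcal N$, with
$\chi_x(\sigma y)=\chi_x(y)^q$. It remains to see that $\F_q$-independent
solutions give $L'$-independent functionals. If not, take a shortest relation
$\sum_i\alpha_i\chi_{x^i}=0$, normalized so that $\alpha_1=1$. Evaluating at $\sigma y$ and
taking $q$-th roots gives $\sum_i\alpha_i^{1/q}\chi_{x^i}=0$. By minimality the two
relations coincide, so all $\alpha_i$ lie in $\F_q$. Evaluating at the unit
vectors gives $\sum_i\alpha_ix^i=0$, contrary to independence.
\end{proof}

Call a series $\beta=O(1)$ \emph{singular} if $\tilde F+\beta\tilde G$ has a kernel of
$\D'$-dimension at least $h$. The second proposition says that two singular series can
start to differ in only a few ways.

Its proof uses the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX02}.
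For nonzero subspaces $U,V$ of a finite separable field extension, that theorem gives
$\dim UV\ge\dim U+\dim V-\dim\{x:xUV\subseteq UV\}$. Here $UV$ is the span
of the products, and dimensions are over the base field of the extension. The last set is an
intermediate field. As $[K:L']$ is prime, nonzero $L'$-subspaces of $K$ satisfy
\begin{equation}\label{eq:kneser}
UV\ne K\quad\Longrightarrow\quad
\dim_{L'}UV\ge\dim_{L'}U+\dim_{L'}V-1.
\end{equation}

\begin{propo}[First-Order Obstruction]\label{prop:tangent}
For every $\beta_0\in K$ and $\nu\ge1$ there is an $L'$-subspace
$\mathcal T_\nu\subseteq K$, of $L'$-dimension at most $p-2h+1$, with the following
property. If $\beta',\beta''$ are singular series with constant term $\beta_0$, and
\[
\beta''-\beta'=\kappa\sigma^{-\nu}+O(\sigma^{-\nu-1}),
\]
then $\kappa\in\mathcal T_\nu$.
\end{propo}

\begin{proof}
For a $\D'$-subspace $\mathcal U\subseteq\D$, let $\lc(\mathcal U)$ be the set of
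constant terms of its elements of degree at most zero. It is an $L'$-subspace of $K$.
It contains the leading coefficient of every nonzero element of $\mathcal U$, since we
may multiply on the right by powers of $\sigma$. Elements of $\mathcal U$ that lift
a basis of $\lc(\mathcal U)$ are $\D'$-independent, by comparison of leading terms.
They span $\mathcal U$, by successive cancellation of leading terms. Thus
$\dim_{L'}\lc(\mathcal U)=\dim_{\D'}\mathcal U$.

Let $\Psi_0=F+\beta_0G$. This polynomial is nonzero, because it agrees with $F$ on
$\ker G$. By (P1), $\dim_{L'}\ker\Psi_0\le h$. We may assume that some singular $\beta$
has constant term $\beta_0$. For any such $\beta$, the operator
$\Psi=\tilde F+\beta\tilde G$ satisfies
\[
\lc(\ker\Psi)\subseteq\ker\Psi_0,\qquad \lc(\im\Psi)\supseteq\im\Psi_0.
\]
The first inclusion forces both kernels to have dimension exactly $h$. Both images
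then have dimension $p-h$, and both inclusions are equalities.

The map $G$ is injective on $\ker\Psi_0$, since $\ker F\cap\ker G=0$. So
$V=\sigma^{-\nu}(G(\ker\Psi_0))$ is an $L'$-subspace of dimension $h$. Define
\[
\mathcal T_\nu=\{\kappa\in K:\ \kappa V\subseteq\im\Psi_0\}.
\]
If $\mathcal T_\nu\ne0$, then \eqref{eq:kneser} gives
$\dim_{L'}\mathcal T_\nu+h-1\le p-h$, which is the required bound.

Now let $\beta',\beta''$ be as in the statement, with operators $\Psi',\Psi''$.
Every $x_0\in\ker\Psi_0$ lifts to some $x=x_0+O(\sigma^{-1})$ in $\ker\Psi'$. Then
\[
\Psi''x=(\beta''-\beta')\tilde Gx
=\kappa\,\sigma^{-\nu}(Gx_0)\,\sigma^{-\nu}+O(\sigma^{-\nu-1}).
\]
Hence $\kappa\,\sigma^{-\nu}(Gx_0)\in\lc(\im\Psi'')=\im\Psi_0$ for every
$x_0\in\ker\Psi_0$. That is, $\kappa\in\mathcal T_\nu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
\emph{Admissibility.} For nonzero $(\alpha,\alpha')\in L^\ell\times L^\ell$, the element
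$\sum_i(\alpha_i+\zeta\alpha_i')\xi_i$ is uniform in $K$, because $\zeta\notin L$.
It lies in $W_0\oplus\zeta W_0$ with probability at most $q^{-T}$. Except with
probability $q^{2\ell s-T}=o(1)$, this happens for no such pair, and then $W$ is
admissible.

\medskip\noindent\emph{Reduction to singular series.}
Let $J=F(L\xi_1+\dots+L\xi_\ell)$. The vectors $F(\xi_i)$ are independent and uniform in
$\im F$, which has dimension $(p-h)T$. This space has at least
$q^{\ell((p-h)T-\ell s)}$ subspaces of $L$-dimension $\ell$, and $J$ is equally
likely to be any of them. So each of them occurs with probability at most
\begin{equation}\label{eq:atom}
q^{-\ell((p-h)T-\ell s)}.
\end{equation}
If $W$ is admissible, then $\dim_LJ=\ell$ and $P_W=P_JF$. By (P3) we can write
\[
P_J=\sigma^{\ell s}\,\Gamma,\qquad
\Gamma=1+\gamma_1\sigma^{-s}+\dots+\gamma_\ell\sigma^{-\ell s},
\]
and $\Gamma$ determines $J$.

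Fix a nontrivial pair $(A,B)$ of degrees at most $e$. Exchanging the roles of $(A,F)$ and
$(B,G)$ if necessary, assume that $A\ne0$ and $\deg B\le\deg A$. Let
\[
\beta=\sigma^{-\ell s}A^{-1}B\,\sigma^{\ell s}=\beta_0+O(\sigma^{-1}).
\]
The pair is nontrivial and $\sigma^{\ell s}$ commutes with $L$, so $\beta\notin L$.
We have
\[
AP_J\tilde F+BP_J\tilde G=AP_J\,(\tilde F+\Gamma^{-1}\beta\,\Gamma\,\tilde G).
\]
Suppose that $W$ is admissible and that $AP_W+BP_W\zeta=AP_JF+BP_JG$ has a kernel of
dimension at least $t$. By \eqref{eq:params}, Proposition~\ref{prop:formal} applies
with $\delta=\ell s+e$. It shows that $\Gamma^{-1}\beta\Gamma$ is singular. Call any
string $(\gamma_1,\dots,\gamma_\ell)\in K^\ell$ for which
$\Gamma^{-1}\beta\Gamma$ is singular \emph{bad}.

\medskip\noindent\emph{Counting bad strings.}
Let $\Gamma,\Gamma'$ come from bad strings that agree before position $i$, and put
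$x=\gamma_i'-\gamma_i$. Then $\Gamma'=(1+\eta)\Gamma$, where
$\eta=x\sigma^{-is}+O(\sigma^{-(i+1)s})$ is a series in $\sigma^{-s}$. In particular
$\eta$ commutes with $L$. A direct calculation gives
\begin{equation}\label{eq:commutator}
\Gamma'^{-1}\beta\Gamma'-\Gamma^{-1}\beta\Gamma
=\Gamma'^{-1}(\beta\eta-\eta\beta)\Gamma.
\end{equation}
Both series on the left are singular and have constant term $\beta_0$. The outer
factors on the right are $1+O(\sigma^{-1})$, so they do not affect the leading term.
Assume that $p\nmid i$. There are two cases.

If $\beta_0\notin L$, put $\nu=is$. Then \eqref{eq:commutator} equals
$\kappa(x)\sigma^{-\nu}+O(\sigma^{-\nu-1})$, with
\[
\kappa(x)=\bigl(\beta_0-\sigma^{-is}(\beta_0)\bigr)\,x.
\]
Since $m/s$ is a power of $p$, we have $\gcd(is,m)=s$. The fixed field of
$\sigma^{is}$ is therefore $L$, and the map $\kappa$ is injective.

If $\beta_0\in L$, we may replace $\beta$ by $\beta-\beta_0$ in the commutator. The series
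$\beta-\beta_0=\sigma^{-\ell s}A^{-1}(B-A\beta_0)\sigma^{\ell s}$ is nonzero and has
degree at least $-e$. Its leading term is thus $\beta_j\sigma^{-j}$ with
$\beta_j\ne0$ and $1\le j\le e$. Put $\nu=is+j$. Then \eqref{eq:commutator} equals
$\kappa(x)\sigma^{-\nu}+O(\sigma^{-\nu-1})$, with
\[
\kappa(x)=\beta_j\,\sigma^{-j}(x)-x\,\sigma^{-is}(\beta_j).
\]
The composition $\sigma^j\kappa$ is given by a nonzero polynomial of degree $j$. By
(P1), $\dim\ker\kappa\le e$.

In either case $\nu$ and the $\F_q$-linear map $\kappa$ depend only on $(A,B)$ and
$i$. Proposition~\ref{prop:tangent} gives $\kappa(x)\in\mathcal T_\nu$. So when
$p\nmid i$, the first $i-1$ entries of a bad string leave at most
$q^{(p-2h+1)T+e}$ possibilities for the $i$-th entry. At each of the at most $\ell/p$
other positions there are at most $q^{pT}$ possibilities. The number of bad
strings is therefore at most
\[
q^{\ell((p-2h+1)T+e)}\,q^{\ell T}.
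\]

\medskip\noindent\emph{Union bound.}
Multiply this count by \eqref{eq:atom} and use \eqref{eq:params}. The probability that $W$ is
admissible and the pair $(A,B)$ violates the lemma is at most
\[
q^{-\ell((h-2)T-e-\ell s)}\le q^{-\ell(h-3)T}\le q^{-\ell\rho m/2}\le q^{-(2e+3)m}.
\]
There are $q^{(2e+2)m}$ pairs of polynomials of degree at most $e$. The total
probability is at most $q^{-m}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKR10} E.~Ben-Sasson, S.~Kopparty, and J.~Radhakrishnan,
\emph{Subspace polynomials and limits to list decoding of Reed--Solomon codes},
IEEE Trans. Inform. Theory, 56 (2010).

\bibitem{BCPZZ26} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang, and K.~Z. Zheng,
\emph{Algorithmic list decoding of Reed--Solomon codes up to capacity},
arXiv:2609.08005, 2026.

\bibitem{BFS99} J.~F. Buss, G.~S. Frandsen, and J.~O. Shallit,
\emph{The computational complexity of some problems of linear algebra},
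J. Comput. System Sci., 58 (1999).

\bibitem{Del78} P.~Delsarte,
\emph{Bilinear forms over a finite field, with applications to coding theory},
J. Combin. Theory Ser. A, 25 (1978).

\bibitem{Gab85} E.~M. Gabidulin,
\emph{Theory of codes with maximum rank distance},
Probl. Inf. Transm., 21 (1985).

\bibitem{GZ16} P.~Gaborit and G.~Z\'emor,
\emph{On the hardness of the decoding and the minimum distance problems for rank codes},
IEEE Trans. Inform. Theory, 62 (2016).

\bibitem{GGG18} V.~Gandikota, B.~Ghazi, and E.~Grigorescu,
\emph{NP-hardness of Reed--Solomon decoding, and the Prouhet--Tarry--Escott problem},
SIAM J. Comput., 47 (2018).

\bibitem{GXYZ24} Z.~Guo, C.~Xing, C.~Yuan, and Z.~Zhang,
\emph{Random Gabidulin codes achieve list decoding capacity in the rank metric},
in Proc. IEEE FOCS, 2024.

\bibitem{GS99} V.~Guruswami and M.~Sudan,
\emph{Improved decoding of Reed--Solomon and algebraic-geometry codes},
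IEEE Trans. Inform. Theory, 45 (1999).

\bibitem{GV05} V.~Guruswami and A.~Vardy,
\emph{Maximum-likelihood decoding of Reed--Solomon codes is NP-hard},
IEEE Trans. Inform. Theory, 51 (2005).

\bibitem{GWX16} V.~Guruswami, C.~Wang, and C.~Xing,
\emph{Explicit list-decodable rank-metric and subspace codes via subspace designs},
IEEE Trans. Inform. Theory, 62 (2016).

\bibitem{HLX02} X.-D. Hou, K.~H. Leung, and Q.~Xiang,
\emph{A generalization of an addition theorem of Kneser},
J. Number Theory, 97 (2002).

\bibitem{Jer26} F.~G. Jeronimo,
\emph{Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes},
arXiv:2609.05870, 2026.

\bibitem{KK08} R.~K\"otter and F.~R. Kschischang,
\emph{Coding for errors and erasures in random network coding},
IEEE Trans. Inform. Theory, 54 (2008).

\bibitem{LLP19} J.~Lavauzelle, P.~Loidreau, and B.-D. Pham,
\emph{RAMESSES, a rank metric encryption scheme with short keys},
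preprint, 2019.

\bibitem{MU07} A.~Montanari and R.~Urbanke,
\emph{Coding for network coding}, arXiv:0711.3935, 2007.

\bibitem{Ore33} O.~Ore,
\emph{On a special class of polynomials},
Trans. Amer. Math. Soc., 35 (1933).

\bibitem{RW16} N.~Raviv and A.~Wachter-Zeh,
\emph{Some Gabidulin codes cannot be list decoded efficiently at any radius},
IEEE Trans. Inform. Theory, 62 (2016).

\bibitem{Ren20} J.~Renner, T.~Jerkovits, H.~Bartz, S.~Puchinger, P.~Loidreau, and A.~Wachter-Zeh,
\emph{Randomized decoding of Gabidulin codes beyond the unique decoding radius},
in Proc. PQCrypto, 2020.

\bibitem{SKK08} D.~Silva, F.~R. Kschischang, and R.~K\"otter,
\emph{A rank-metric approach to error control in random network coding},
IEEE Trans. Inform. Theory, 54 (2008).

\bibitem{SKK10} D.~Silva, F.~R. Kschischang, and R.~K\"otter,
\emph{Communication over finite-field matrix channels},
IEEE Trans. Inform. Theory, 56 (2010).

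\bibitem{VV86} L.~G. Valiant and V.~V. Vazirani,
\emph{NP is as easy as detecting unique solutions},
Theoret. Comput. Sci., 47 (1986).

\bibitem{WSB10} A.~Wachter, V.~Sidorenko, and M.~Bossert,
\emph{A basis for all solutions of the key equation for Gabidulin codes},
in Proc. IEEE ISIT, 2010.

\bibitem{WZ13} A.~Wachter-Zeh,
\emph{Bounds on list decoding of rank-metric codes},
IEEE Trans. Inform. Theory, 59 (2013).

\bibitem{XY18} C.~Xing and C.~Yuan,
\emph{A new class of rank-metric codes and their list decoding beyond the unique decoding radius},
IEEE Trans. Inform. Theory, 64 (2018).

\bibitem{YZ26} C.~Yuan and R.~Zhu,
\emph{Random Gabidulin codes achieve list decoding capacity over arbitrary base fields},
arXiv:2612.01276, 2026.

\end{thebibliography}

\end{document}
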